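\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newcommand\C{\mathbf C}
\newcommand\Q{\mathbf Q}
\newcommand\Z{\mathbf Z}
\newcommand\PP{\mathbf P}
\newcommand\Gr{\mathbf G}
\newcommand\hG{\widehat G}
\newcommand\tD{\widetilde\Delta}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Sym{Sym}

\begin{document}
\title[$K3$ surfaces of genus 10 and decompositions of trivectors]
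{$K3$ surfaces of genus 10 and varieties of decompositions of trivectors in
ten variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general trivector $T$ in ten variables has a 12-dimensional family of
presentations as a sum of six decomposable trivectors. We prove that the
variety of these presentations is the complement of an ample divisor in a
smooth hyperk\"ahler 12-fold $X(T)$ of $K3^{[6]}$ type. The divisor is twice a
polarization of square 110 and divisibility 10, and the $X(T)$ form a locally
complete family. The proof rests on a duality between five solids and six
lines in $\PP^6$, which shows that a limit of $X(T)$ is birational to the
Hilbert scheme of six points on a $K3$ surface of genus 10.
\end{abstract}
\maketitle

\section{Sums of decomposable trivectors and the associated $K3$ surfaces of
genus 10}

\subsection{}\label{setup}
Let $V$ be a complex vector space of dimension 10 and let $\Lambda=\wedge^3V$,
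a space of dimension 120. Let $G=\Gr(3,V)$, and let $\hG\subset\Lambda$ be the
22-dimensional variety of nonzero decomposable trivectors. The sum map
$$s:\hG^6\to\Lambda,\qquad (P_1,\dots,P_6)\mapsto P_1+\dots+P_6$$
is dominant (cf. \cite{AOP}, or \ref{critical} below), while the sums of five
terms depend on at most 110 parameters. So for general $T\in\Lambda$ the six
summands are always linearly independent, and $s^{-1}(T)$ is closed in
$(\hG\cup\{0\})^6$. The quotient by the symmetric group,
$$D(T)=s^{-1}(T)/\mathfrak S_6,$$
is smooth and affine of dimension 12. We call it the \emph{variety of
decompositions} of $T$.

The group $SL(V)$ is transitive on $\hG$ and the stabilizer has no nontrivial
characters, so $\hG$ has an invariant volume form. Dividing the product form
on $\hG^6$ by a volume form of $\Lambda$ gives a nowhere vanishing 12-form on
$s^{-1}(T)$. Since $\dim\hG$ is even, it descends to a form $\omega$ on $D(T)$.

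\subsection{}\label{history}
For symmetric tensors the corresponding objects are the varieties of sums of
powers. Mukai found that for a plane sextic one obtains a $K3$ surface of
genus 20 \cite{Mu2}. Iliev and Ranestad found that for a cubic 4-fold one
obtains a hyperk\"ahler 4-fold \cite{IR}. To our knowledge the latter has
remained the only hyperk\"ahler manifold of dimension greater than two known
to arise from the decompositions of a general tensor. Locally complete
families in higher dimensions have come from other sources: twisted cubics
\cite{LLSS}, Lagrangian degeneracy loci \cite{IKKR}, stable objects on cubic
and Gushel--Mukai 4-folds \cite{BLM,PPZ}, and projective bundles on
hyperk\"ahler 4-folds \cite{OG}. We shall see that the varieties $D(T)$
compactify to a locally complete family of hyperk\"ahler 12-folds. One hint of
the analogy with sextic curves and cubic 4-folds is a result of Bernardi and
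Vanzo: a general sum of five elements of $\hG$ has exactly two such
presentations, and both lie on an elliptic curve \cite{BV}.

\subsection{}\label{collide}
We first allow two summands to collide. The \emph{support} of $R\in\Lambda$ is
the smallest subspace $V'\subset V$ with $R\in\wedge^3V'$. Let $M$ be the set
of trivectors with 6-dimensional support. It is open in the total space of the
third exterior power of the tautological bundle on $\Gr(6,V)$, so it is smooth
of dimension 44.

On $\wedge^3\C^6$ there is an irreducible quartic invariant $Q$ and a cubic
covariant $R\mapsto\widehat R$ with the following properties
(cf. \cite{Don,Hit}). If $Q(R)\ne0$, then $R$ is in a unique way a sum of two
decomposable trivectors, namely
\begin{equation}\label{split}
P_{1},P_2=\tfrac12\bigl(R\pm\widehat R/\sqrt{Q(R)}\,\bigr).
\end{equation}
If $Q(R)=0$ and $R$ has full support, then $\widehat R$ is nonzero and
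decomposable, and $R$ is a general tangent vector to $\hG$ at $\widehat R$.

For general $T$ let
$$A(T)=\{(R_1,R_2,R_3)\in M^3\mid R_1+R_2+R_3=T\},$$
and let $\tD\subset A(T)$ be the reduced divisor $Q(R_1)Q(R_2)Q(R_3)=0$. Then
$A(T)$ is smooth, and \eqref{split} defines an \'etale map
$A(T)\setminus\tD\to D(T)$. A linear form $\ell$ on $\Lambda$ gives a regular
function
$$N_\ell=\ell(P_1)\cdots\ell(P_6)$$
on $D(T)$. By \eqref{split}, for general $\ell$ its polar divisor on $A(T)$ is
$\tD$.

\begin{lemma}\label{volume}
The pullback of $\omega$ extends to a nowhere vanishing form on $A(T)$.
\end{lemma}
\begin{proof}
The canonical bundle of $\Gr(6,V)$ and the determinant of the third exterior
power of the tautological bundle are both $\cO(-10)$. Hence $M$ has an
$SL(V)$-invariant volume form. Since $SL(V)$ has a dense orbit on $\hG^2$, the
pullback of this form under the sum $\hG^2\dashrightarrow M$ is a nonzero
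constant multiple of the product form. Now divide the product form on $M^3$ by
the volume form of $\Lambda$.
\end{proof}

\subsection{}\label{k3}
Write $V=W\oplus E$ with $\dim W=3$ and $\dim E=7$, and let $w$ generate
$\wedge^3W$. The tangent space to $\hG$ at $w$ is
$\wedge^3W\oplus(\wedge^2W\otimes E)$. We write the projection from it as
$$\Lambda\to\bar\Lambda=\wedge^3E\oplus(W\otimes\wedge^2E),\qquad
T\mapsto\bar T=(\varphi,\beta).$$
Let $G_2=\Gr(2,E^*)$, with tautological bundle $\cL$, and let $\cN$ be the
dual of the subbundle $\wedge^2\cL\wedge E^*\subset\wedge^3E^*\otimes\cO$. It
has rank 5 and determinant $\cO(4)$. Thus $\varphi$ is a section of $\cN$, and
$\beta$ is a triple of sections of $\cO(1)$. We denote their common zero
scheme by $S=S(\bar T)$.

We call $\varphi$ \emph{nondegenerate} if it lies in the open $GL(E)$-orbit.
Its zero scheme $\Omega_\varphi$ is then a 5-fold of degree 18 and Picard
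number one that spans a $\PP^{13}$. It is homogeneous under the stabilizer of
$\varphi$. For general $\bar T$ the linear section $S\subset\PP^{10}$ is a
$K3$ surface of genus 10, and the general $K3$ surface of genus 10 is of this
form \cite{Mu1}.

\begin{remark}
This $K3$ surface also occurs in the work of Debarre, Han, O'Grady and Voisin
\cite{DHOV} on degenerations of Debarre--Voisin 4-folds. As in \cite{BD} and
\cite{IR}, we shall recognize our variety by specializing it to a Hilbert
scheme of points. Here we have no smooth compactification to start from, and we
obtain one with the method of Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}.
\end{remark}

The main theorems are \ref{main} and \ref{complete}. They rest on a
correspondence between sets of six points of $S$ and presentations of $\bar T$
with five terms, which is the subject of the second section.

\subsection{Notation}\label{notation}
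An open subset is \emph{big} if its complement has codimension at least two.
Let $Y$ be a smooth simply connected projective variety of dimension $d\geq2$
with $\Pic Y=\Z h$. We write $\cH_n(Y)$ for the Hilbert scheme of curvilinear
subschemes of length $n$. It is smooth and irreducible, and its regular
functions are constant. The nonreduced schemes form a prime divisor, the
\emph{diagonal}, of class $2\delta$. Up to codimension two, $\cH_n(Y)$ is the
quotient by $\mathfrak S_n$ of the blowup of $Y^n$ along its diagonals. It
follows that $\delta$ and the symmetrization of $h$, again denoted $h$, form a
basis of $\Pic\cH_n(Y)\otimes\Q$. The canonical class is $K_Y+(d-2)\delta$.
For a vector bundle $\mathcal F$ on $Y$, the bundle with fibres
$H^0(\mathcal F|_Z)$ has determinant
$c_1(\mathcal F)-(\operatorname{rank}\mathcal F)\,\delta$.

For the $K3$ surface $S$, the scheme $\cH_6(S)$ is big in the full Hilbert
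scheme $S^{[6]}$. The Beauville--Bogomolov form $q$ on
$H^2(S^{[6]},\Z)=H^2(S,\Z)\oplus\Z\delta$ has $q(h)=18$ and $q(\delta)=-10$
\cite{Bea}. The \emph{divisibility} of a class $x$ is the positive generator
of the ideal $q(x,H^2(S^{[6]},\Z))$.

\section{Geometry of five solids and six lines in $\PP^6$}

\subsection{}\label{incidence}
Let $G_3=\Gr(3,E)$, with tautological bundle $\cU$. A point $U\in G_3$ defines
a solid $\PP(U^\perp)$ in $\PP^6=\PP(E^*)$, and a point $L\in G_2$ defines a
line. We call $U$ and $L$ \emph{incident} if the solid meets the line, that
is, if $L\to U^*$ has rank at most one. Equivalently,
$\wedge^2L\perp\wedge^2U$, or $\wedge^2L\wedge E^*\perp\wedge^3U$. The points
incident to a given $U$, or to a given $L$, form a Schubert variety of
codimension two. For finite schemes $Z'\subset G_3$ and $Z\subset G_2$ we
consider the sequences
\begin{gather}
0\to H^0(\cO_{Z'}(1))^*\to\wedge^3E\to H^0(\cN|_Z)\to0,\label{seqa}\\
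0\to H^0(\wedge^2\cU^*|_{Z'})^*\to\wedge^2E\to H^0(\cO_Z(1))\to0.\label{seqb}
\end{gather}
When $Z'=\{U_i\}$ is reduced, their first terms are $\bigoplus\wedge^3U_i$ and
$\bigoplus\wedge^2U_i$.

\begin{lemma}\label{bott}
{\rm(a)} Let $Z'$ consist of five points, and let $Z\subset G_2$ be the
intersection of their Schubert varieties. If $Z$ is finite, then it has length
$6$ and \eqref{seqb} is exact.

{\rm(b)} Let $Z$ consist of six points, and let $Z'\subset G_3$ be the
intersection of their Schubert varieties. If $Z'$ is finite, then it has
length $5$ and \eqref{seqa} is exact.
\end{lemma}
\begin{proof}
(a) Each Schubert variety has the Hilbert--Burch resolution
$\cL(-1)\to\wedge^2U_i\otimes\cO(-1)\to\cO$. The tensor product of these five
complexes has length $10=\dim G_2$ and is exact outside $Z$. By the acyclicity
lemma it resolves $\cO_Z$. After a twist by $\cO(1)$ its terms are sums of
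bundles $\cL^{\otimes k}(1-m)$ with $0\le k\le m\le5$. These are in turn sums
of bundles $\Sym^a\cL(-b)$ with $a=k-2j\ge0$ and $b=m-1+j$, $j\ge0$. By Bott's
theorem such a bundle has no cohomology if $2\le b\le6$ or $1\le a+b\le5$. The
first condition holds for $m\ge3$, and the second for $m=2$ and for $m=k=1$.
The only remaining terms are $\bigoplus\wedge^2U_i\otimes\cO\to\cO(1)$. So
\eqref{seqb} is exact, and $Z$ has length $21-15$.

(b) The resolutions are now $\cO(-1)^2\to\cU^*(-1)\to\cO$, and in the same way
their tensor product resolves $\cO_{Z'}$. The twisted terms are sums of Schur
powers $\Sigma^\mu\cU^*(1-m)$ with $|\mu|\le m\le6$. By Bott's theorem there
is no cohomology if one of the numbers
$$\mu_1+7-m,\qquad\mu_2+6-m,\qquad\mu_3+5-m$$
lies in $\{0,1,2,3\}$. The third does for $2\le m\le5$, and the second does
for $m=6$. The terms with $m\le1$ give an exact sequence
$$0\to\bigoplus\wedge^2L_j\otimes(E^*/L_j)\to\wedge^3E^*\to
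H^0(\cO_{Z'}(1))\to0,$$
which is the dual of \eqref{seqa}. The length of $Z'$ is $35-30$.
\end{proof}

By Kleiman's transversality theorem these intersections are in general finite
and reduced. They define rational maps
$f:\cH_5(G_3)\dashrightarrow\cH_6(G_2)$ and
$g:\cH_6(G_2)\dashrightarrow\cH_5(G_3)$ between varieties of dimension 60.

\begin{lemma}\label{birational}
The maps $f$ and $g$ are birational and inverse to each other.
\end{lemma}
\begin{proof}
It is enough to show that $f$ is generically finite, since then $g(f(Z'))$ is
a set of five points containing $Z'$. By \eqref{seqb}, $f(Z')$ determines the
15-dimensional space $B=\bigoplus\wedge^2U_i$. The differential of
$(U_i)\mapsto B$ is the direct sum of five maps
$T_{U_i}G_3\to\Hom(\wedge^2U_i,\wedge^2E/B)$. By symmetry and semicontinuity
it suffices to find $U_1,\dots,U_4$ such that, for general $U_5$, the sum $B$
is direct and determines $U_5$ up to finitely many choices.

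Let $x_1,\dots,x_7$ be coordinates on $E$, and take the coordinate subspaces
with indices $246$, $257$, $347$, $356$. The 2-forms vanishing on them are
spanned by the nine forms $x_i\wedge x_j$ with $\{i,j\}$ contained in one of
the triples $123$, $145$, $167$. They restrict onto $\wedge^2U_5^*$, with
kernel $B^\perp$. So the sum is direct, and $B$ determines the nine
restrictions up to $GL(U_5)$. A basis of a 3-dimensional space is determined
up to sign by its three pairwise wedge products. Hence $B$ determines the
restrictions of $x_1,\dots,x_7$ to $U_5$ up to $GL(U_5)$ and signs.
\end{proof}

\subsection{}\label{classes}
Let $h',\delta'$ be the classes of \ref{notation} on $\cH_5(G_3)$, and let
$h,\delta$ be those on $\cH_6(G_2)$. The determinants of the four bundles
of sections in \eqref{seqa} and \eqref{seqb} are
$$a'=h'-\delta',\qquad a=4h-5\delta,\qquad b'=2h'-3\delta',\qquad
b=h-\delta.$$
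The canonical classes are $K'=-7h'+10\delta'$ and $K=-7h+8\delta$. Thus
$$K'=-a'-3b',\qquad K=-a-3b,\qquad\delta'=2a'-b',\qquad\delta=4b-a.$$

\begin{proposition}\label{duality}
The map $f$ is an isomorphism between big $GL(E)$-invariant open subsets of
$\cH_5(G_3)$ and $\cH_6(G_2)$, on which \eqref{seqa} and \eqref{seqb} are
exact. On this common open set $\cH$ we have
$$h'=11h-14\delta,\qquad\delta'=7h-9\delta.$$
\end{proposition}
\begin{proof}
A symmetric divisor class on $G_3^5$ or $G_2^6$ has the form $(m,\dots,m)$,
and we call $m$ its degree. \emph{The degree of a symmetric $SL(E)$-invariant
effective divisor is divisible by $7$.} Indeed, its equation is invariant, and
the centre of $SL(E)$ acts on it with weight $-15m$ or $12m$.

Let $J\subset G_2\times G_3^5$ be the set of $(L,U_1,\dots,U_5)$ with $L$
incident to each $U_i$. It is a bundle over $G_2$ whose fibre is a product of
Schubert varieties, so it is normal and irreducible. It has degree 6 over
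$G_3^5$. There is therefore a big symmetric open set $O'\subset G_3^5$ over
which $J$ is finite and nonsingular, with nonsingular branch divisor. Over
$O'$ the projection has the local form $(z_1^e,z_2,\dots,z_{60})$. Its fibres
are thus curvilinear, and $f$ induces a morphism $O'\to\cH_6(G_2)$. The
maximal minors of $\bigoplus\wedge^3U_i\to\wedge^3E$ have degree 1, so by the
first paragraph they have no common divisor. We may thus assume that this map
is injective on $O'$.

By \ref{bott}(a), the class $f^*b$ has degree 2 on $O'$. By \ref{bott}(b) and
\ref{birational}, there is a map
$$\wedge^3E\big/\textstyle\bigoplus\wedge^3U_i\to H^0(\cN|_Z)$$
of bundles on $O'$ which is generically an isomorphism. If its determinant
vanishes on a divisor of degree $m$, then $f^*a$ has degree $1+m$, and
$f^*\delta=f^*(4b-a)$ has degree $7-m$. The set $O'$ is simply connected and
$J$ is irreducible, so $J$ is branched over $O'$. Hence $7-m>0$, and since $7$
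divides $m$ we get $m=0$. So both sequences are exact on $O'$. Moreover $f^*K$
has degree $-7$, as does the canonical class of $O'$. Therefore the Jacobian
of $f$ has no zeros, and $f$ is an open embedding on $O'/\mathfrak S_5$.

The same argument applies to $g$ on a big open set $O\subset G_2^6$. There
$g^*a'$ has degree 4 by \ref{bott}(b), the class $g^*b'$ has degree $1+m$, and
$g^*\delta'=g^*(2a'-b')$ again has degree $7-m$. So $m=0$, both sequences are
exact on $O$, and $g$ is an open embedding on $O/\mathfrak S_6$.

Since both covers are branched, $g(O)$ meets the diagonal of $\cH_5(G_3)$ and
$f(O')$ meets that of $\cH_6(G_2)$. Hence the union of the $GL(E)$-translates
of $O'/\mathfrak S_5$ and $g(O)$ is big on both sides. We take it for $\cH$.
Exactness gives $a=a'$ and $b=b'$, and the formulas follow.
\end{proof}

\subsection{}\label{bundle}
Let $\cB$ be the total space of the subbundle
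$\wedge^3\cU\oplus(W\otimes\wedge^2\cU)$ of $\bar\Lambda\otimes\cO$ on $G_3$.
We write its points as $y=\lambda u+\gamma$, where $u$ generates $\wedge^3U$
and $\gamma\in W\otimes\wedge^2U$. Let $\hG'\subset\hG$ be the big open set of
trivectors whose support meets $W$ trivially. Such a support is the graph of a
map $U\to W$, so $P\mapsto\bar P$ is an isomorphism from $\hG'$ onto
$\{\lambda\ne0\}\subset\cB$. Its inverse is
\begin{equation}\label{lift}
P(y)=\lambda u+\gamma+\lambda^{-1}\gamma^\sharp+\lambda^{-2}(\det\gamma)\,w,
\end{equation}
where $\gamma^\sharp\in\wedge^2W\otimes U$ is the adjugate of the $3\times3$
matrix $\gamma$.

Let $\cV$ be the total space of the vector bundle of rank 50 on $\cH$ with
fibres $H^0(\cB^*|_{Z'})^*\subset\bar\Lambda$. Over a reduced $Z'=\{U_i\}$,
a point of $\cV$ is a sum $y_1+\dots+y_5$ with $y_i\in\cB$ over $U_i$. So
$\cV$ is birational to $\hG^5/\mathfrak S_5$, in such a way that the natural
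map $\cV\to\bar\Lambda$ becomes $\bar P_1+\dots+\bar P_5$. On the other hand
\eqref{seqa} and \eqref{seqb} say that
$$\cV=\{(Z,\bar T)\in\cH\times\bar\Lambda\mid Z\subset S(\bar T)\}.$$
The fibre of $\cV$ over $\bar T$ is therefore an open subscheme of the Hilbert
scheme of $S(\bar T)$.

\begin{proposition}\label{big}
For very general $\bar T$, the fibre of $\cV$ over $\bar T$ is a big open
subset of $S^{[6]}$.
\end{proposition}
\begin{proof}
Let $\varphi$ be nondegenerate. We first show that $\cH$ meets
$\cH_6(\Omega_\varphi)$ in a big open set. Let $Y\subset\cH_5(G_3)$ be the
scheme of those $Z'$ which span a $\PP^4$ containing $[\varphi]$. It is a
general fibre of the map to $\wedge^3E$ from a vector bundle on an open subset
of $\cH_5(G_3)$. So $Y$ is smooth and $Y\cap\cH$ is big in $Y$. By
\eqref{seqa}, $Y\cap\cH=\cH_6(\Omega_\varphi)\cap\cH$.

In a suitable basis, and with wedge signs omitted,
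\begin{align*}
\varphi&=e_0(e_1e_4+e_2e_5+e_3e_6)+e_1e_2e_3+e_4e_5e_6\\
&=(e_0+e_1)e_2e_3+(e_0+e_4)e_5e_6+e_0e_1e_4+e_0(e_2+e_6)(e_5-e_3).
\end{align*}
Thus $[\varphi]$ lies in the $\PP^3$ spanned by four points $U_1,\dots,U_4$ of
$G_3$. This gives two complete curves in $Y$. For the first, add a fifth point
which moves on a curve in $G_3$ disjoint from the $\PP^3$. On it $h'$ has
positive degree and $\delta'$ has degree zero. For the second, replace $U_1$
by a double point whose direction moves in a general pencil. On it $h'$ has
degree zero and $\delta'$ has nonzero degree. So $\Pic Y=\Pic(Y\cap\cH)$ has
rank at least two. Hence the surjection
$$\Q^2=\Pic\cH_6(\Omega_\varphi)\otimes\Q\to\Pic(Y\cap\cH)\otimes\Q$$
is injective. A prime divisor of $\cH_6(\Omega_\varphi)$ is never torsion,
because regular functions are constant. So every prime divisor meets $\cH$.

The pairs $(Z,\beta)$ such that $Z\in\cH_6(\Omega_\varphi)$ spans a $\PP^5$
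and $\beta$ vanishes on $Z$ form a vector bundle over an open subset of
$\cH_6(\Omega_\varphi)$. Hence, for general $\beta$, the set $\cH$ is big
among those $Z\in\cH_6(S)$ which span a $\PP^5$. It remains to see that these
form a big subset of $\cH_6(S)$. They include the general point of the
diagonal. We may assume that $\Pic S=\Z h$, and then no $\PP^4$ contains a
curve of $S$. So the linearly dependent sets of six points depend on at most
10 parameters.
\end{proof}

\begin{lemma}\label{critical}
The map $s:\hG^6\to\Lambda$ is smooth on a big open set.
\end{lemma}
\begin{proof}
By homogeneity we may fix $P_6=w$. Then $s$ is smooth at a point if and only
if $\hG^5\to\bar\Lambda$ is smooth at $(P_1,\dots,P_5)$. Suppose that the
critical locus of the latter map contains an irreducible component $\Gamma$ of
codimension at most one. It is invariant under $GL(E)$ and under rescaling of
each $P_i$. At its general point all $P_i$ lie in $\hG'$ and $\{U_i\}$ is a
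reduced point of $\cH$, so there $\hG^5\dashrightarrow\cV$ is \'etale. The
image of $\Gamma$ in $G_3^5$ dominates some four of the factors. We have just
seen that a nondegenerate $\varphi$ is a sum of four decomposable trivectors.
So $\varphi$ is nondegenerate at the general point of $\Gamma$.

Fix such a $\varphi$, and consider the vector bundle of pairs $(Z,\beta)$ over
$\cH_6(\Omega_\varphi)\cap\cH$. If $S$ is a smooth surface along $Z$, then the
fibre of $\cV\to\bar\Lambda$ is smooth of the expected dimension 12 at $Z$. So
$\Gamma$ gives a locus of codimension at most one in this bundle, invariant
under the connected stabilizer of $\varphi$, on which the three differentials
$d\beta$ are dependent at some point $x\in Z$.

Let $e$ be the dimension of the intersection of the span of $Z$ with the
projective tangent space to $\Omega_\varphi$ at $x$. The linear forms
vanishing on $Z$ induce a subspace of dimension $5-e$ in
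$T_x^*\Omega_\varphi$. For general $Z$ we have $e=0$, so dependence has
codimension three in the fibre. At the general point of an invariant divisor
of $\cH_6(\Omega_\varphi)$, the scheme $Z$ contains five general points, one
of which is $x$. This is clear for the diagonal, and otherwise it holds
because no invariant divisor of $\Omega_\varphi^6$ is pulled back from a
single factor. So there $e\le1$, and the differentials of a general $\beta$
are independent. In either case we have a contradiction.
\end{proof}

\section{The variety of decompositions $D(T)$}

\begin{proposition}\label{irreducible}
For general $T$ the variety $s^{-1}(T)$, and hence $D(T)$, is irreducible.
\end{proposition}
\begin{proof}
Let $I=(\hG^6\setminus s^{-1}(0))/\C^*$. Let $p:\PP'\to\PP(\Lambda)$ be the
normalization of $\PP(\Lambda)$ in the algebraic closure of its function field
in $\C(I)$. The map $I\to\PP(\Lambda)$ factors through $\PP'$, and we must
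show that $p$ has degree one. At a point where $I\to\PP(\Lambda)$ is smooth it
has a local analytic section. Since $\PP'$ is normal, $p$ is \'etale at the
image of such a point.

Let each $P_i$ move linearly in the cone over a general line of $G$. This
gives a curve $\PP^1\subset I$ which maps isomorphically onto a line
$l\subset\PP(\Lambda)$. By \ref{critical} and Kleiman's theorem for $GL(V)^6$,
it avoids the critical locus. So its image in $\PP'$ is a connected component
of $p^{-1}(l)$, along which $p$ is \'etale. By Bertini's connectedness theorem
\cite[Theorem 3.3.3]{Laz}, the preimage of any line under a finite surjective
map from an irreducible variety is connected. So $p$ has degree one.
\end{proof}

\subsection{}\label{defX}
Let $\mathcal R_k(T)$ be the space of regular functions on $D(T)$ whose
pullback to $A(T)$ has poles of order at most $k$ along $\tD$. Informally,
these functions grow at most like $N_\ell^k$ when two summands collide. Put
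$$X(T)=\Proj\bigoplus_{k\ge0}\mathcal R_k(T),$$
and let $\Delta\subset X(T)$ be the zero scheme of $1\in\mathcal R_1(T)$. The
union of the $\mathcal R_k(T)$ is the coordinate ring of the affine variety
$D(T)$, so $X(T)\setminus\Delta=D(T)$. These definitions make sense over any
field of characteristic zero and commute with field extensions.

\begin{theorem}\label{main}
For general $T\in\wedge^3\C^{10}$, the scheme $X(T)$ is a smooth projective
hyperk\"ahler $12$-fold, deformation equivalent to $S^{[6]}$. The complement
$\Delta$ of the variety of decompositions $D(T)$ is a reduced ample divisor.
Its class is $2H$, where $H$ is primitive of square $110$ and divisibility
$10$.
\end{theorem}

\noindent\emph{Proof.}
Choose $T$ very general, in particular with coordinates algebraically
independent over $\Q$ and with $\Pic S=\Z h$. Let
$$T_t=T+t^{-1}w,$$
and let $\cD$ be the total space of the family of the $D(T_t)$, for general
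$t\ne0$. We study the limit $t\to0$ by letting one summand go to infinity in
the direction $w$. For $c\in\C$, $\psi\in\Hom(W,E)$ and $y\in\bar\Lambda$ put
$$\rho_t(c,\psi,y)=(1+t\psi)\cdot\bigl((t^{-1}+c)w+y\bigr)-t^{-1}w,$$
where $1+t\psi\in SL(V)$ and $\bar\Lambda$ is viewed as a subspace of
$\Lambda$. This is polynomial in $t$, and $\rho_0=cw+\psi\cdot w+y$ is a
linear isomorphism onto $\Lambda$. We always assume that $1+tc\ne0$. Then
$\rho_t$ is an open embedding, since $c$, $\psi$ and $y$ can be recovered in
turn from the components of $\rho_t$.

Let $\cB^\circ\subset\cB$ be the big open set of points that lie in only one
fibre of $\cB$. For $t\neq0$, the trivector $t^{-1}w+\rho_t$ is decomposable
if $y=0$, and it lies in $M$ exactly when $y\in\cB^\circ$. So the two families
\begin{align*}
\cD'&=\{P_1+\dots+P_5+\rho_t(c,\psi,0)=T,\quad P_i\in\hG\}/\mathfrak S_5,\\
\cA&=\{R_1+R_2+\rho_t(c,\psi,y)=T,\quad R_i\in M,\ y\in\cB^\circ\}
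\end{align*}
over the $t$-line have generically finite rational maps onto $\cD$, and the
general fibre of $\cA$ is open in $A(T_t)$. Their fibres $D_0$ and $A_0$ at
$t=0$ are given by
$$\bar P_1+\dots+\bar P_5=\bar T\qquad\text{and}\qquad
\bar R_1+\bar R_2+y=\bar T.$$
As $\bar T$ is general, these are smooth of dimension 12, so both families are
smooth along $t=0$. By \ref{bundle} and \ref{big}, $D_0$ is birational to
$S^{[6]}$.

Let $v$ be the restriction to $\C(\cD)$ of the order of vanishing along $D_0$.
Then $v(t)=1$. The natural map $\cD'\to\Sym^6G$ factors rationally through
$\cD$. On $D_0$ it is $[P_1]+\dots+[P_5]+[w]$, which is generically injective.
So the residue field of $v$ is $\C(S^{[6]})$. Let $\overline\cD$ be the
normalization of the closure of $\cD$ in $\PP^1\times\Sym^6G$. We conclude
that \emph{the fibre of $\overline\cD$ at $t=0$ has a component of
multiplicity one which is birational to $S^{[6]}$}, with valuation $v$.

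Every component of $A_0$ also induces $v$. Indeed, near its general point
$R_1$ and $R_2$ split by \eqref{split}. The equation
$P_5+\rho_t(c',\psi',0)=\rho_t(c,\psi,y)$ defines a local isomorphism
$(t,P_5,c',\psi')\mapsto(t,c,\psi,y)$, because it does so at $t=0$. Thus $\cA$
and $\cD'$ are locally isomorphic there, compatibly with their maps to $\cD$.

The residue of $tN_\ell$ at $v$ is $\ell(w)n_\ell$, where
$n_\ell=\ell(P_1)\cdots\ell(P_5)$. Let $\Theta$ be the polar divisor of
$n_\ell$ on $S^{[6]}$, for general $\ell$. The rest of the proof is divided
into four lemmas. The first says that $\cA$ sees every divisor of $S^{[6]}$.

\begin{lemma}\label{theta}
On a dense open subset of $A_0$, the map $\pi:A_0\dashrightarrow S^{[6]}$ is a
quasi-finite morphism with big image, and $\pi^*\Theta$ is the divisor
$Q(R_1)Q(R_2)\lambda^2=0$. The class of $\Theta$ is $20h-26\delta$.
\end{lemma}
\begin{proof}
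By \ref{big} it suffices to prove the corresponding statements for the
generically finite map $M\times M\times\cB^\circ\dashrightarrow\cV$, and then
to pass to a general fibre over $\bar\Lambda$.

Let $F_1\subset\cV$ be the preimage of the diagonal of $\cH_5(G_3)$. Let $F_2$
be the closure of the locus where $Z'$ is reduced and some
$y_i=\lambda_iu_i+\gamma_i$ has $\lambda_i=0$. Outside these two prime
divisors, $y_i=\bar P_i$ with $P_i\in\hG'$. Such a point is the image of
$(P_1+P_2,P_3+P_4,y_5)$ unless the supports of two of the $P_i$ meet, which
happens in codimension 5. The divisor $\lambda=0$ dominates $F_2$. Over a
double point of $G_3$, a general element of $H^0(\cB^*)^*$ is the image in
$\bar\Lambda$ of a general tangent vector to $\cB$, hence of a general tangent
vector to $\hG'$. So the divisor $Q(R_1)=0$ dominates $F_1$. Thus the
quasi-finite locus has big image.

By \eqref{split} and \eqref{lift}, the polar divisor of $n_\ell$ on
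$M\times M\times\cB^\circ$ is $Q(R_1)Q(R_2)\lambda^2=0$. Near $Q(R_1)=0$ the
points $[P_1],[P_2]=[\widehat R_1\pm\sqrt{Q(R_1)}\,R_1]$ differ to first order
in $\sqrt{Q(R_1)}$, and in general so do $U_1$ and $U_2$. Hence the map is
unramified along this divisor, as it clearly is along $\lambda=0$. So $n_\ell$
has polar divisor $F_1+2F_2$ on $\cV$. Similarly, $\bigotimes\lambda_iu_i$ is
a rational section of $\cO(-h')$ with divisor $F_2-F_1$. Since $F_1=2\delta'$,
we get from \ref{duality}
\[\Theta=2\delta'+2(2\delta'-h')=20h-26\delta.\qedhere\]
\end{proof}

Let $K=\C((\tau))$ with $t=\tau^m$, for any $m\geq1$. After base change to
$\C[[\tau]]$ the families $\cD'$ and $\cA$ remain smooth, with the same
special fibres. So $v$ extends to the function field of $D(T_t)$ over $K$,
with uniformizer $\tau$ and the same residue field. For an effective divisor
$B$ on the generic fibre $\cA_K$, let $\Gamma(B)$ be the $K$-space of rational
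functions on $D(T_t)$ whose poles on $\cA_K$ are bounded by $B$.

\begin{lemma}\label{bounded}
The space $\Gamma(B)$ has finite dimension. If $\xi\in\Gamma(k\tD)$ and
$v(\xi)=0$, then the residue of $\xi$ lies in $H^0(S^{[6]},k\Theta)$.
Furthermore $\dim\Gamma(k\tD)\le h^0(S^{[6]},k\Theta)$.
\end{lemma}
\begin{proof}
Let $\bar B$ be the closure of $B$, and let $\xi\in\Gamma(B)$ with $v(\xi)=0$.
Then $\xi$ has no pole along any component of $A_0$, so the poles of its
restriction to $A_0$ are bounded by $\bar B|_{A_0}$. By \ref{theta}, every
prime divisor of $S^{[6]}$ is dominated by a prime divisor of $A_0$. So the
poles of the residue of $\xi$ on $S^{[6]}$ are bounded by a divisor that
depends only on $B$. Since $K$ is complete, each finite-dimensional subspace
of $\Gamma(B)$ has a basis with linearly independent residues. This bounds the
dimension.

For $y=\lambda u+\gamma$ we have $Q(aw+y)=a^2\lambda^2+4a\det\gamma$. So the
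closure of $\tD$ has equation
$$Q(R_1)Q(R_2)\Bigl(\lambda^2+\frac{4t}{1+tc}\det\gamma\Bigr)=0.$$
By \ref{theta} it restricts to $\pi^*\Theta$, and the other two assertions
follow.
\end{proof}

\begin{lemma}\label{model}
After a finite base change $C\to\PP^1$, and after shrinking $C$ around a point
$0$ over $t=0$, the family $\cD$ has a projective birational model $\cX\to C$
with the following properties.
\begin{enumerate}
\item $\cX$ is $\Q$-factorial and terminal, and $K_\cX\sim_\Q0$.
\item The fibre $X_0$ is reduced and irreducible with canonical singularities,
and its valuation is $v$.
\item The horizontal part $\Delta$ of the polar divisor of a general $N_\ell$
is semiample over $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be a smooth projective model of the generic fibre of $\cD$.
Uniruledness specializes to all components of a fibre, and $S^{[6]}$ is not
uniruled. So $Y$ is not uniruled, and $K_Y$ is pseudoeffective \cite{BDPP}.
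Let $B$ be an effective divisor on $Y$, and let $B'$ be its pullback under the
map $\cA_K\dashrightarrow Y_K$, which is defined on a big open set. By
\ref{volume}, if $\xi\omega^j$ is a section of $jK_Y+B$ then
$\xi\in\Gamma(B')$. By \ref{bounded}, $h^0(jK_Y+B)$ is therefore bounded
independently of $j$. This means that $K_Y$ has numerical dimension zero in
the sense of Nakayama. A smooth projective variety with this property has a
minimal model whose canonical class is torsion (cf. \cite{Nak,Dru,Gon}).

We now use \cite[Theorem 1.1 and Remark 1.4]{KLSV}, which is local on the
base. Suppose that the generic fibre of a projective family over a curve has
such a minimal model, and that a special fibre has a component of multiplicity
one which is not uniruled. Then, after a finite base change, there is a
relative minimal model satisfying (1), whose special fibre is the birational
transform of that component and has canonical singularities. Applied to
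$\overline\cD$, this gives (1) and (2).

The divisor $\Delta$ is movable over $C$. It is also big over $C$, since the
$N_\ell$ define the generically injective map to $\Sym^6G$. By \cite{BCHM} and
the base point free theorem, the $(K_\cX+\varepsilon\Delta)$-minimal model
program over $C$ is a finite sequence of flops, after which $\Delta$ is
semiample. The flops preserve (1). The pair $(\cX,X_0)$ is purely log terminal
by inversion of adjunction, and the flops preserve this too. So the new $X_0$
is log terminal with $K_{X_0}\sim_\Q0$. Since it is not uniruled, it is
canonical, as at the end of the proof in \cite{KLSV}.
\end{proof}

From now on $K$ is the completion of $\C(C)$ at $0$. A generator of $jK_{X_K}$
has the form $\xi\omega^j$ with $\xi\in\Gamma(0)$, and $\Gamma(0)=K$ by
\ref{bounded}. So the order of $\omega$ along a divisor $F$ over $X_K$ is the
discrepancy of $F$. A prime divisor of $A(T_t)$ or of $D(T_t)$ induces a
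valuation $e\cdot\operatorname{ord}_F$ for some $F$ and some $e\ge1$. By
\ref{volume},
$$e\cdot\operatorname{ord}_F(\omega)+e-1=0.$$
As $X_K$ is terminal, $e=1$ and $F$ is a divisor on $X_K$. Now $\Delta$ and
$\tD$ are both polar divisors of $N_\ell$, so
\begin{equation}\label{chain}
H^0(X_K,k\Delta)\subset\mathcal R_k(T_t)\subset\Gamma(k\tD).
\end{equation}

\begin{lemma}\label{smooth}
The fibre $X_0$ is a smooth hyperk\"ahler manifold birational to $S^{[6]}$.
The divisor $\Delta|_{X_0}$ is ample, and it is the transform of $\Theta$.
\end{lemma}
\begin{proof}
Let $X_0'\to X_0$ be a $\Q$-factorial terminalization \cite{BCHM}. Then $X_0'$
is a minimal model of $S^{[6]}$. Any $\Q$-factorial terminal minimal model of
a projective hyperk\"ahler manifold is smooth (\cite[Proposition 6.4]{GLR},
based on \cite{Nam}). So $X_0'$ is hyperk\"ahler, and we may identify its
divisors and its lattice $H^2$ with those of $S^{[6]}$.

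Let $\Delta_0$ be the pullback of $\Delta$ to $X_0'$. Since $tN_\ell$ is a
section of $\cO(\Delta)$, we have $\Theta\le\Delta_0$. Choose $k$ such that
$k\Delta$ is free over $C$. Along any given prime divisor of $X_0'$, the
residue of a suitable section of $k\Delta$ has the full pole allowed by
$k\Delta_0$. By \eqref{chain} and \ref{bounded} this gives
$\Delta_0\le\Theta$. So $\Delta_0=\Theta$ is nef, of class $2(10h-13\delta)$,
and
$$q(10h-13\delta)=1800-1690=110.$$

The orthogonal complement of $\Theta$ in $\Z h\oplus\Z\delta$ is generated by
$$r=13h-18\delta,\qquad q(r)=-198.$$
The class $r$ has divisibility one, so it is primitive in the dual lattice
$H_2(X_0',\Z)$. Hence every nonzero curve class orthogonal to $\Theta$ has
square at most $-198$. But on a projective manifold of $K3^{[n]}$ type, every
extremal ray of the cone of curves contains a curve class of square at least
$-(n+3)/2$ \cite[Proposition 2]{BHT}. So $\Theta$ vanishes on no extremal ray,
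and it is ample on $X_0'$. Since it is pulled back from $X_0$, we get
$X_0'=X_0$.
\end{proof}

We can now finish the proof of \ref{main}. After shrinking $C$, the map
$\cX\to C$ is a smooth family of hyperk\"ahler manifolds. They are of
$K3^{[6]}$ type, as birational hyperk\"ahler manifolds are deformation
equivalent \cite{Huy}. The divisor $\Delta$ is relatively ample of class $2H$,
where $H$ specializes to $10h-13\delta$. This class is primitive, of square
110 and divisibility $\gcd(10,130)=10$.

By Kodaira vanishing, $h^0(X_K,k\Delta)=h^0(S^{[6]},k\Theta)$. By
\ref{bounded}, the inclusions \eqref{chain} are therefore equalities, and
$(X_K,\Delta)$ is the pair $(X(T_t),\Delta)$ of \ref{defX}. Suppose that a
component $F$ of $\Delta$ is not induced by a component of $\tD$. Then all
sections of $k\Delta+F$ lie in $\mathcal R_k(T_t)=H^0(X_K,k\Delta)$, which is
impossible for large $k$ since $\Delta$ is ample. So $\Delta$ is the image of
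$\tD$, and it is reduced.

Finally, the coordinates of $T_t$ are algebraically independent over $\Q$.
Hence $X(T_t)$ is obtained by field extension from $X(\eta)$, where $\eta$ is
the generic point of $\Lambda$ over $\Q$. So $X(\eta)$ is smooth and
projective, and its boundary is reduced, ample and equal to the image of
$\tD$. These properties spread out to a smooth family over a dense open subset
of $\Lambda$. They identify $\mathcal R_k(T)$ with the sections of $k\Delta$
on the fibre over $T$, so this fibre is $X(T)$. The pullback of the family to
$C$ agrees generically with $\cX$, and the theorem follows. \qed

\begin{theorem}\label{complete}
For very general $T$ we have $\Pic X(T)=\Z H$. The pairs $(X(T),H)$ form a
locally complete family: they fill a dense subset of a $20$-dimensional
component of the moduli space of polarized hyperk\"ahler $12$-folds.
\end{theorem}
\begin{proof}
Let $N$ be the geometric Picard group of $X(\eta)$, which is the Picard group
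of the very general $X(T)$. By specialization in the smooth family $\cX$, it
is a primitive sublattice of $\Pic X_0=\Z h\oplus\Z\delta$ containing $H$.
Suppose that $N$ is the whole lattice. The Galois group of $\Q(\eta)$ fixes
$H$ and preserves the top intersection form on $N$, so by the Fujiki relation
it preserves $q$. It therefore acts through the group generated by the
reflection in $r$. This reflection is not integral, because
$$2q(h,r)/q(r)=-468/198.$$
So the action is trivial, and $\Pic X(\eta)$ has rank two.

On the other hand $\Pic\hG^6=0$. So the generic fibre of $s$ has trivial
Picard group, and $\Pic D(\eta)$ is torsion. The complement $\Delta$ of
$D(\eta)$ is irreducible over $\Q(\eta)$, since it is dominated by the generic
fibre of the irreducible divisor $Q(R_1)=0$ in $M^3$. Hence $\Pic X(\eta)$ has
rank one. This contradiction shows that $N=\Z H$.

Let $\mathcal M$ be the closure of the set of all $(X(T),H)$ in the moduli
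space, whose components have dimension 20. It is irreducible and contains
points of Picard number one. So its points of higher Picard number lie in
countably many proper closed subsets. Among these points are the limits $X_0$,
which are birational to $S^{[6]}$ for a very general $K3$ surface $S$ of genus
10. Their periods depend on 19 parameters. Hence $\dim\mathcal M=20$.
\end{proof}

\subsection{}
Trivectors in ten variables have 20 moduli \cite{DV}. So by \ref{complete},
$X(T)$ determines a general $T$ up to $GL(V)$ and finitely many choices. The
lattice $H^\perp$ has discriminant $110\cdot10/10^2=11$. For cubic and
Gushel--Mukai 4-folds the corresponding discriminants are 3 and 4, so the very
general $X(T)$ is not among the moduli spaces of \cite{BLM} and \cite{PPZ}.
The primitive lattice of the Debarre--Voisin 4-fold of $T$ \cite{DV} does have
discriminant 11. For the 4-folds of \cite{IR} the analogue of the following
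question has a negative answer \cite{RV}.

\begin{problem}
Do $X(T)$ and the Debarre--Voisin $4$-fold of $T$ have isomorphic primitive
Hodge structures of weight two?
\end{problem}

Both $G$ and the cubic Veronese embedding of $\PP^5$ have dimension $2i+1$,
where $\cO(i)$ is the anticanonical bundle. The same holds for $(\PP^1)^5$,
$(\PP^3)^3$ and $\PP^5\times\Gr(2,6)$.

\begin{problem}
Are the varieties of minimal decompositions of general tensors in
$(\C^2)^{\otimes5}$, $(\C^4)^{\otimes3}$ and $\C^6\otimes\wedge^2\C^6$
birational to hyperk\"ahler manifolds of dimensions $4$, $6$ and $8$?
\end{problem}

\end{document}
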